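\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\usepackage{geometry}

\newcommand{\sddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\vphi}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\MA}{{\rm MA}}
\newcommand{\Fut}{{\rm Fut}}
\newcommand{\Val}{{\rm Val}}
\newcommand{\Ric}{{\rm Ric}}
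\newcommand{\Scal}{{\rm Scal}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\dv}{{\rm div}}
\newcommand{\ord}{{\rm ord}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{On the Yau-Tian-Donaldson conjecture for singular Fano fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every K-polystable polarized log Fano fibration carries a shrinking gradient K\"ahler-Ricci soliton that is complete at infinity. The total space may have arbitrary klt singularities, which need not lie in a compact set, and nothing is assumed about the geometry at infinity. This is the existence part of the Yau-Tian-Donaldson conjecture of Sun and Zhang, for all klt pairs. Together with the stable degeneration theorem, it produces a shrinking soliton from every germ of a log Fano fibration, and in particular from every extremal contraction of the minimal model program.
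\end{abstract}

\tableofcontents

\section{Introduction}

The Yau-Tian-Donaldson conjecture predicts that an algebraic stability condition decides whether a canonical K\"ahler metric exists. For compact Fano varieties this is now a theorem. After the smooth case \cite{CDS15,Tia15}, Li, Tian and Wang \cite{LTW21} treated singular varieties that have a suitable resolution with non-positive discrepancies, and this restriction was lifted in \cite{LTW22,Li22,LXZ22}. There are parallel results for K\"ahler-Ricci solitons on log Fano pairs \cite{HL23,BLXZ23} and for Ricci-flat cones \cite{CS19,Li21}.

The steps of the minimal model program, however, are Fano only relative to a base. The metrics expected to model them under the K\"ahler-Ricci flow are non-compact shrinking solitons. Sun and Zhang \cite{SZ24} showed that every complete K\"ahler-Ricci shrinker has the following algebraic structure (with $\Delta=0$).

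\begin{defn}
A \emph{polarized log Fano fibration} $(X,\Delta,\xi)$ consists of:
\begin{enumerate}
\item[(1)] a klt pair $(X,\Delta)$, with $\Delta$ an effective $\bQ$-divisor, and a projective morphism $\pi:X\to Y$ onto a normal affine variety, such that $\pi_*\mathcal O_X=\mathcal O_Y$ and $L:=-(K_X+\Delta)$ is $\pi$-ample;
\item[(2)] an effective action of an algebraic torus $\bT$ on $(X,\Delta)$ whose induced action on $Y$ has a unique fixed point $o$;
\item[(3)] a \emph{Reeb vector} $\xi$ in the Lie algebra $\ft$ of the compact torus $T\subset\bT$. This means that $\la\alpha,\xi\ra>0$ for every non-zero weight $\alpha$ of $H^0(Y,\mathcal O_Y)$.
\end{enumerate}
\end{defn}

Log Fano pairs are the case where $Y$ is a point, and log Fano cones are the case $X=Y$. Between these extremes lie the equivariant divisorial contractions, flipping contractions and Mori fibre spaces over cones. Since the compact case is known, \emph{we assume throughout that $\dim Y>0$}.

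Sun and Zhang defined K-polystability for these objects and conjectured that it is equivalent to the existence of a shrinker \cite[Conjecture 6.1]{SZ24}. Singularities are an essential part of this problem. The varieties in the minimal model program are singular, and the K-polystable degeneration of a smooth fibration need not be smooth.

Put $n=\dim X$ and $X^\circ=X^{\rm reg}\setminus{\rm Supp}\,\Delta$. We write Hermitian metrics additively. A $T$-invariant metric $\vphi$ on $L$ defines a measure $e^{-\vphi}$ on $X$ and, where it is smooth, a canonically normalized moment map $\mu_\vphi$ (see Section \ref{sec-comp}).

\begin{defn}\label{defn-shrinker}
A \emph{K\"ahler-Ricci shrinker} on $(X,\Delta,\xi)$ is a continuous $T$-invariant psh metric $\vphi$ on $L$ such that $\omega=\sddb\vphi$ is a smooth K\"ahler metric on $X^\circ$, the function $f=\la\mu_\vphi,\xi\ra$ is bounded near every point of $X$, and
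\begin{equation}\label{eq-shrinker}
e^{-f}\omega^n=e^{-\vphi}.
\end{equation}
It is \emph{complete at infinity} if every path of finite length in $X^\circ$ stays in a compact subset of $X$.
\end{defn}

Equation \eqref{eq-shrinker} gives $\Ric(\omega)+\sddb f=\omega$ on $X^\circ$. When $X^\circ=X$, completeness at infinity is ordinary completeness. Our main result is the following.

\begin{thm}\label{thm-main}
Every K-polystable polarized log Fano fibration admits a K\"ahler-Ricci shrinker that is complete at infinity. Moreover:
\begin{enumerate}
\item[(1)] the scalar curvature of $\omega$ is non-negative on $X^\circ$, and $f\to+\infty$ at infinity in $X$;
\item[(2)] $\mu_\vphi$ pushes $\omega^n/((2\pi)^nn!)$ forward to the algebraic Duistermaat-Heckman measure. In particular $\int e^{-f}\omega^n/((2\pi)^nn!)$ is the weighted volume $\mathbb W(\xi)$.
\end{enumerate}
\end{thm}

Han, Miao, Qi, Wang and Zhang \cite[Theorem 1.1]{HMQWZ} proved that every germ of a log Fano fibration, with no torus action assumed, degenerates canonically in two steps to a K-polystable polarized log Fano fibration. Theorem \ref{thm-main} puts no condition on the singularities, so it applies to all of these degenerations.

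\begin{cor}
Let $(X,\Delta)\to Y\ni o$ be a germ of a log Fano fibration, for instance a $(K_X+\Delta)$-negative extremal contraction of a klt pair near one of its fibres. Then its canonical K-polystable degeneration carries a K\"ahler-Ricci shrinker that is complete at infinity.
\end{cor}

Earlier existence results in the literature need a large symmetry group, a cone structure or an analytic hypothesis. We mention the examples in \cite{FIK03,BCCD24}, the toric case \cite{CHTX}, and the work of Wang and Zhu \cite{WZ26} on classes of toric manifolds and $\mathbf G$-manifolds. On resolutions of K\"ahler cones, existence is derived from properness of the Ding functional in \cite{Pro26}. For smooth $X$, the reverse implication and uniqueness are due to Esparza and Zhang \cite{EZ26}, after \cite{CE25}. We do not treat these two questions for singular $X$, and we do not identify the metric completion of $(X^\circ,\omega)$ with $X$.

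There is no model metric at infinity to start from, and the discrepancies of a resolution can have either sign. As in \cite{WZ26}, we solve soliton equations in growing classes $L_k$ on a compactification $\bar X$ and let $k\to\infty$. The task is to obtain estimates independent of $k$ from K-polystability alone. This is done in four steps.

{\bf Step 1:} We show that K-polystability implies a uniform inequality $A\ge\delta S$, with $\delta>1$, for suitably normalized invariant valuations. We work on the anticanonical cone of $X$ and follow the strategy of \cite{BJ20,XZ20,LXZ22,BLXZ23}, using the finite generation theorem of \cite{XZ25}. Minimizers of weighted $\delta$-invariants of fibrations are also studied in \cite[Section 6]{HMQWZ}.

{\bf Step 2:} The Ding energy is linear in the weight $e^{-\la y,\xi\ra}$, which lives on an unbounded polyhedron. We split the weight into two compactly supported pieces and a small remainder. Each piece comes from a compact log Fano pair of higher dimension, whose Ding energy is proper by Step 1 and \cite{HL23}. The properness of the first piece absorbs the remainder. This gives a properness estimate independent of $k$. The idea of absorbing an error into the slope at one fixed parameter comes from \cite{LTW21}.

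{\bf Step 3:} We prove that the solutions on $\bar X$ have non-negative scalar curvature. The soliton field is tangent to all exceptional divisors, so second derivatives along it can be estimated whatever the signs of the discrepancies. With a Ko\l odziej estimate for truncated potentials, this gives local bounds of all orders on $X^\circ$, independent of $k$.

{\bf Step 4:} We pass to the limit. The estimate for truncated potentials makes $f$ proper, and the scalar curvature bound makes $\sqrt{f+n+1}$ Lipschitz. Completeness follows.

Section \ref{sec-prelim} sets up the compactifications and states the results that we quote. Steps 1 to 4 occupy Sections \ref{sec-alg} to \ref{sec-limit}, in that order.

\section{Preliminaries}\label{sec-prelim}

\subsection{K-polystability}

Fix $\ell\ge1$ such that $\ell L$ is Cartier and the ring
\[
R=\bigoplus_{m\in\ell\bZ_{\ge0}}R_m,\qquad R_m=H^0(X,mL),
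\]
is generated by $R_\ell$ over $R_0$. The torus acts canonically on $L$. We write $R_m=\bigoplus_\alpha R_{m,\alpha}$, where $t^*s=t^\alpha s$ for $s\in R_{m,\alpha}$. These spaces are finite dimensional, and their elements are called \emph{homogeneous}. The closure $P\subset\ft^*$ of $\{\alpha/m:R_{m,\alpha}\neq0,\ m>0\}$ is a polyhedron. For each Reeb vector $\eta$ we have $\la y,\eta\ra\ge c|y|-C$ on $P$, with $c>0$. The Duistermaat-Heckman measure and the weighted volume are
\[
\nu=\lim_{m\to\infty}m^{-n}\sum_\alpha\dim R_{m,\alpha}\,\delta_{\alpha/m},\qquad \mathbb W(\xi)=\int_Pe^{-\la y,\xi\ra}d\nu .
\]
The measure $\nu$ is absolutely continuous, has support $P$ and grows polynomially. We set
\[
v(y)=\mathbb W(\xi)^{-1}e^{-\la y,\xi\ra},\qquad \|u\|=\int_P(1+|y|)|u|\,d\nu .
\]

A \emph{special test configuration} is a flat $\bT\times\bC^*$-equivariant family $(\cX,\Delta_\cX)\to\cY\to\bC$, identified over $\bC^*$ with the product family, such that $K_\cX+\Delta_\cX$ is $\bQ$-Cartier and the central fibre $(X_0,\Delta_0,\xi)$ is a polarized log Fano fibration. Let $\tau$ be the coordinate on $\bC$. Let $F^iR_m$ consist of the $s$ for which $\tau^{-i}s$ extends to a section of $-m(K_{\cX/\bC}+\Delta_\cX)$. The Futaki invariant is the derivative of the weighted volume of $X_0$ in the new direction:
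\[
\Fut=-\lim_{m\to\infty}m^{-n}\sum_{\alpha,i}\frac im\,e^{-\la\alpha,\xi\ra/m}\dim\gr_F^iR_{m,\alpha}.
\]

\begin{defn}[\cite{SZ24}, see also \cite{CE25,HMQWZ}]
$(X,\Delta,\xi)$ is \emph{K-polystable} if $\Fut\ge0$ for all special test configurations, with equality only for product configurations.
\end{defn}

From now on $(X,\Delta,\xi)$ is K-polystable. We replace $\bT$ by a torus of largest dimension that contains it and acts effectively on $(X,\Delta)$. For special test configurations equivariant under the new torus,
\begin{equation}\label{eq-K}
\Fut\ge0,\quad\text{and }\Fut>0\text{ if $\bT\times\bC^*$ acts on $X_0$ with finite kernel.}
\end{equation}
Indeed, in the latter case the configuration cannot be a product, by maximality. The product configurations defined by cocharacters $\pm\eta$ of $\bT$ give
\begin{equation}\label{eq-bary}
\int_Py\,v\,d\nu=0 .
\end{equation}
In particular $0$ is an interior point of $P$.

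\subsection{Compactifications}\label{sec-comp}

Fix an integral Reeb vector $\chi$. Fix an integer $k_0\ge2$ such that $R_\ell$ is generated over $R_0$ by homogeneous sections with $\la\alpha,\chi\ra<\ell k_0$. Let $\bC^*$ act on $X\times\bC^d$ by $(x,z)\mapsto(\chi(t)x,tz)$. For an integer $k\ge k_0$, give the pull-back of $L$ the extra weight $-k$. Its invariant plurisections are spanned by
\begin{equation}\label{eq-sections}
s\,z^I,\qquad s\in R_{m,\alpha},\quad\la\alpha,\chi\ra+|I|=mk .
\end{equation}
Their common zero set is $\pi^{-1}(o)\times\{0\}$, and all stabilizers outside this set are finite. So the quotient of the complement is a projective variety with an ample $\bQ$-line bundle. It is locally a finite quotient of a slice, hence klt together with the image of $\Delta$. We use two cases.

\begin{itemize}
\item For $d=1$ we get a compactification $\bar X$ of $X=\{z=1\}$, independent of $k$, and an ample extension $L_k$ of $L$. Its moment polytope is $P_k=P\cap\{\la y,\chi\ra\le k\}$. The class $L_k$ is affine in $k$, which defines it for real $k\ge k_0$.
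\item For $d=k$ the linearization is the anticanonical one and the action is free in codimension one. The quotient is therefore a log Fano pair $(Z_k,\Delta_{Z_k})$. Its open subset $\{z\ne0\}$ is a bundle over $\mathbb P^{k-1}$ with fibre $X$.
\end{itemize}

Let $M\to\bar X$ be an equivariant resolution, obtained by blowing up centres outside $X^\circ$, such that $M\setminus X^\circ=\bigcup E_i$ is a simple normal crossing divisor. Let $s_i$ be the defining section of $E_i$. The pair $(X\times\bC,\Delta\times\bC-(k-1)\{z=0\})$ is sub-klt. Hence, for a smooth metric $\vphi$ on $L_k$,
\begin{equation}\label{eq-measure}
e^{-\vphi}=\prod_i|s_i|^{2a_i}\,dV\quad\text{on }M,\qquad a_i=a_i(k)>-1,
\end{equation}
with $dV$ a smooth positive volume form. All $L^p$ norms of densities refer to a fixed smooth volume form on $M$.

\emph{All metrics below are $T$-invariant.} For $\eta\in\ft$, let $e^\eta\in\bT$ be the element that acts on $R_{m,\alpha}$ by $e^{\la\alpha,\eta\ra/2}$, and put $\vphi^\eta=(e^\eta)^*\vphi$. If $\vphi$ is psh, then $\vphi^\eta$ is convex in $\eta$. The moment map is defined by $\la\mu_\vphi,\eta\ra=\frac d{dt}\big|_{t=0}\vphi^{t\eta}$.

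Choose homogeneous $g_1,\dots,g_N\in R_0$ of the same $\chi$-weight $a>0$ whose only common zero is $o$. Put
\[
\rho=\frac1a\log\sum|g_i|^2,\qquad K=\{\rho\le0\}\subset X .
\]
Then $K$ is compact and $\rho\circ e^{t\chi}=\rho+t$. Let $\psi$ be a Fubini-Study metric on $L_{k_0}$. Let $\kappa(x)\ge\max(x,0)$ be a smooth convex function, with equality for $|x|\ge1$. Our reference metric on $L_k$ is
\[
\psi_k=\psi+(k-k_0)\kappa(\rho).
\]
It is smooth and positively curved. The sections \eqref{eq-sections} with $I=0$ have no common zero outside $\pi^{-1}(o)$. Comparing $\psi$ with the metric that they define gives
\begin{equation}\label{eq-psi}
|\psi^{t\chi}-\psi-k_0t|\le C_0\quad\text{on }\{\rho\ge-1\},\text{ for all }t\ge0 .
\end{equation}

We say that a psh metric $\vphi$ on $L$ over $X$ has \emph{slope at most $k$} if $\vphi^{t\chi}-kt$ is non-increasing in $t$. By convexity and \eqref{eq-psi}, psh metrics on $L_k$ have this property. Conversely, flowing a point back to $K$ and using \eqref{eq-psi} shows that
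\begin{equation}\label{eq-extend}
\vphi\text{ has slope at most }k\text{ and }\vphi\le\psi\text{ on }K\quad\Longrightarrow\quad\vphi\le\psi_k+C_0 .
\end{equation}
So the psh metrics of slope at most $k$ are exactly the psh metrics on $L_k$. We denote by $\cH_k$ the bounded ones, that is, those with $\vphi-\psi_k$ bounded.

Fix a smooth probability measure $d\lambda$ with compact support in $X^\circ\cap\{\rho<-1\}$. The curvature of $\psi_k$ is at most $Ck$ times that of $\psi$. The usual compactness of quasi-psh functions gives, with $C$ independent of $k$,
\begin{equation}\label{eq-sup}
\sup(\vphi-\psi_k)\le\int(\vphi-\psi)\,d\lambda+Ck\quad\text{for all psh metrics $\vphi$ on }L_k .
\end{equation}

\subsection{Energy functionals and truncation}

Put $\MA(\vphi)=(\sddb\vphi)^n/((2\pi)^nn!)$ and $\cL(\vphi)=-\log\int_Xe^{-\vphi}$. The functional $\cL$ is increasing and $\bT$-invariant. For an integer $k\geq k_0$, a continuous function $u$ on $P_k$ and $\vphi\in\cH_k$, the weighted Monge-Amp\`ere measure $\MA_u(\vphi)$ and its energy $E_u(\vphi)$ are defined in \cite{BWN14,HL23} (see also \cite{Li21}). We normalize by $E_u(\psi_k)=0$. Both are linear in $u$, and they have the following properties.

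\begin{enumerate}
\item[(E1)] $\MA_u(\vphi)$ has mass $\int_{P_k}u\,d\nu$ and lies between $(\min u)\MA(\vphi)$ and $(\max u)\MA(\vphi)$. It equals $u(\mu_\vphi)\MA(\vphi)$ on invariant open subsets of $X^\circ$ where $\vphi$ is $C^1$.
\item[(E2)] $E_u(\vphi^\eta+a)=E_u(\vphi)+\int_{P_k}(a+\la y,\eta\ra)u\,d\nu$. For $u\ge0$,
\[
\int(\vphi-\vphi')\MA_u(\vphi)\le E_u(\vphi)-E_u(\vphi')\le\int(\vphi-\vphi')\MA_u(\vphi').
\]
\item[(E3)] Let $u>0$ have mass one. Then $\MA_u$ and $E_u$ extend to the finite energy class $\cE^1$, and $\MA_u(\vphi)$ determines $\vphi$ up to a constant. The energy is upper semicontinuous, and continuous along decreasing sequences. The sets $\{\vphi\le\psi_k+C,\ E_u\ge-C\}$ are $L^1$-compact. A minimizer of $\cL-E_u$ on $\cE^1$ solves $\MA_u(\vphi)=e^{-\vphi}/\int e^{-\vphi}$.
\end{enumerate}
The last assertion follows from the differentiability of $E_u$ composed with the psh envelope, so the signs of the $a_i$ in \eqref{eq-measure} play no role in it. From \cite{EGZ09,CGZ13} we also use:
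\begin{enumerate}
\item[(E4)] Every psh metric on $L_k$ is a decreasing limit of smooth ones. If $\vphi\in\cE^1$ and $\MA(\vphi)$ has $L^p$ density for some $p>1$, then $\vphi$ is continuous, and ${\rm osc}(\vphi-\psi_k)$ is bounded in terms of $k$, $p$ and the $L^p$ norm.
\end{enumerate}

To compare different values of $k$ we use a partial Legendre transform, as in \cite{BWN14}:
\[
\Pi_k\vphi=\inf_{t\ge0}\big(\vphi^{-t\chi}+kt\big).
\]
By Kiselman's minimum principle \cite{Kis78}, this is the largest psh metric of slope at most $k$ below $\vphi$. The operator $\Pi_k$ commutes with $\bT$.

\begin{lem}\label{lem-cut}
{\rm(1)} Let $\vphi\ge\psi_k-C$ be a psh metric on $L$ that is smooth on $X^\circ$. Assume that $(\mu_\vphi)_*\MA(\vphi)=\nu$ on $\{\la y,\chi\ra<k\}$, as is the case when $\vphi\in\cH_{k'}$ with $k'\ge k$. Put $\Omega=\{x\in X^\circ:\la\mu_\vphi(x),\chi\ra<k\}$. Then $\Pi_k\vphi\in\cH_k$, we have $\Pi_k\vphi=\vphi$ on $\Omega$, and $\MA(\Pi_k\vphi)=\mathbf 1_\Omega\MA(\vphi)$.

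{\rm(2)} Let $u\ge0$ be continuous on $P$ and vanish where $\la y,\chi\ra\ge k$. For $k'\ge k$ and smooth $\vphi\in\cH_{k'}$ we have $E_u(\vphi)\le E_u(\Pi_k\vphi)$. Here the two energies are computed on $L_{k'}$ and $L_k$ respectively.
\end{lem}

\begin{proof}
(1) We have $\Pi_k\vphi\ge\psi_k-C$, so $\Pi_k\vphi\in\cH_k$. On $\Omega$ the convex function in the infimum has positive derivative at $t=0$, so $\Pi_k\vphi=\vphi$ there. The open set $\Omega$ has mass $\nu(P_k)$, which is the total mass of $\MA(\Pi_k\vphi)$.

(2) Put $\vphi_t=(1-t)\psi_{k'}+t\vphi$ and $e(t)=E_u(\Pi_k\vphi_t)$. By (1) and (E1), $\MA_u(\Pi_k\vphi_t)=\MA_u(\vphi_t)$, and $\Pi_k\vphi_t=\vphi_t$ almost everywhere for this measure. Since $\Pi_k$ decreases metrics, (E2) gives
\[
\int(\vphi_s-\vphi_t)\MA_u(\vphi_s)\le e(s)-e(t)\le\int(\vphi_s-\vphi_t)\MA_u(\vphi_t).
\]
Thus $e'(t)=\frac d{dt}E_u(\vphi_t)$. Finally $e(0)\ge0$, because $\Pi_k\psi_{k'}\ge\psi_k$.
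\end{proof}

\subsection{Properness and finite generation}

The first result below is the valuative criterion for properness of Han and Li. For $g=1$ it is due to Li \cite{Li22}. Here $S_g$, $\cD_g$ and $J_g$ are the $g$-weighted expected vanishing order, Ding energy and $J$-functional. Twisting a $\bT$-invariant valuation by $\eta\in\ft$ adds $\la\alpha,\eta\ra$ to its value on rational functions of weight $\alpha$.

\begin{thm}[\cite{HL23}]\label{thm-HL}
Let $(Z,\Delta_Z)$ be a log Fano pair and $\bG$ a connected reductive group of automorphisms with connected centre $\bT$. Let $g$ be a smooth positive function on the moment polytope of $\bT$ for which the weighted barycentre is $0$. Suppose that, for some $\delta'>1$, every $\bG$-invariant divisorial valuation has a twist $w$ with $A_{Z,\Delta_Z}(w)\ge\delta'S_g(w)$. Then there are $c,C>0$ such that
\[
\cD_g(\Phi)\ge c\inf_{t\in\bT}J_g(t^*\Phi)-C
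\]
for all bounded psh metrics $\Phi$ on $-(K_Z+\Delta_Z)$ invariant under a fixed maximal compact subgroup of $\bG$.
\end{thm}

The second is the local form of the finite generation theorem of \cite{LXZ22}.

\begin{thm}[{\cite[Theorem 4.1]{XZ25}}]\label{thm-XZ}
Let $({\rm Spec}\,R,B)$ be klt. Let $w$ be a valuation centred at a closed point and monomial on a log resolution $(W,E)$. Let $\Gamma$ be an effective $\bQ$-Cartier $\bQ$-divisor such that $({\rm Spec}\,R,B+\Gamma)$ is lc and has $w$ as an lc place. Suppose that the strict transform of $\Gamma$ dominates an effective ample $\bQ$-divisor whose support contains no stratum of $E$. Then $\gr_wR$ is finitely generated, and the induced degeneration of the pair is klt.
\end{thm}

\section{Uniform stability of K-polystable fibrations}\label{sec-alg}

\subsection{Valuations on the anticanonical cone}

Let $\cC={\rm Spec}\,R$, with the action of $\hat\bT=\bC^*\times\bT$. Its vertex lies in every orbit closure. The total space of $-\ell L$ maps properly and birationally to $\cC$. Give it the boundary formed by the pull-back of $\Delta$ and $(1-1/\ell)$ times the zero section. This pair is klt, and its log canonical divisor is trivialized by a form of weight $(m,\alpha)=(1,0)$. Pushing forward gives a klt pair $(\cC,\Delta_\cC)$.

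Let $\Val$ be the set of $\hat\bT$-invariant real valuations that are non-negative on $R$ and have finite log discrepancy $A=A_{\cC,\Delta_\cC}$ (see \cite{JM12}). If $w\in\Val$, its restriction $w_X$ to $\bC(X)$ has a centre on $X$. Computing on the total space of $-\ell L$, we find $a\ge0$ with
\begin{equation}\label{eq-wX}
w(s)=w_X(s)+am\quad(s\in R_m),\qquad A(w)=A_{X,\Delta}(w_X)+a .
\end{equation}
The log canonical threshold of a homogeneous element is attained at the vertex. The Izumi inequality of \cite{Li18} therefore gives
\begin{equation}\label{eq-izumi}
0\le w(s)\le C\,A(w)(m+|\alpha|)\qquad(0\neq s\in R_{m,\alpha}).
\end{equation}

Let $r=\dim\bT$. Choose a flag valuation $\mathfrak v$ on the field $\bC(X)^\bT$, with value group $\bZ^{n-r}$. Choose elements $e_{m,\alpha}\in{\rm Frac}\,R$ of weight $(m,\alpha)$ that depend multiplicatively on $(m,\alpha)$. To $0\ne s\in R_{m,\alpha}$, $m>0$, attach the point $m^{-1}(\alpha,\mathfrak v(s/e_{m,\alpha}))\in\bR^n$. The closure $\Sigma$ of these points is convex. It projects onto $P$, and Lebesgue measure pushes forward to $\nu$. The part $\Sigma_k$ lying over $P_k$ is an Okounkov body of $L_k$.

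The concave transform $G_w$ of \cite{BC11} is the least upper semicontinuous concave function on $\Sigma$ that is at least $w(s)/m$ at the point attached to each $s$. Put
\[
S_u(w)=\int_\Sigma G_w\,u\,dx,\qquad S=S_v,\qquad\theta(w)=\inf\{w(s)/m:\ s\in R_{m,0},\ m>0\}.
\]
By \eqref{eq-izumi},
\begin{equation}\label{eq-Su}
|S_u(w)|\le C\|u\|A(w).
\end{equation}
The ring $\bigoplus_mR_{m,0}$ is finitely generated. So there is $m_0\ge2$ such that $m_0\theta(w)$ is the minimum of $w$ on $R_{m_0,0}$, for every $w$.

The \emph{twist} of $w$ by $(a,\eta)\in\bR\times\ft$ takes the value $w(s)+am+\la\alpha,\eta\ra$ at $s\in R_{m,\alpha}$. Whenever the twist is again non-negative on $R$,
\begin{equation}\label{eq-twist}
\text{twisting by $(a,\eta)$ adds $a$ to each of $A$, $S$ and $\theta$.}
\end{equation}
For $A$ this is the standard formula for twists (compare \cite{Li22,XZ20}), as the trivializing form has weight $(1,0)$. For $S$ it follows from \eqref{eq-bary}.

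Call $w$ \emph{normalized} if $\theta(w)=0$. In that case $a=0$ in \eqref{eq-wX}. Every $w\in\Val$ has a normalized twist. Indeed, $h(y)=\inf\{w(s)/m:s\in R_{m,my},\ m>0\}$ is a convex function on the rational points of $P$, and $0$ is an interior point. Hence $h(y)\ge\theta(w)+\la y,\eta\ra$ for some $\eta$. The twist by $(-\theta(w),-\eta)$ is non-negative on $R_m$ for $m>0$. It is non-negative on $g\in R_0$ too, as one sees from $g^js$ with $j\to\infty$.

A normalized valuation that is trivial on $\bC(X)^\bT$ is itself trivial. It is given by a linear function of $(m,\alpha)$ which is non-negative on the weight cone and vanishes at the interior point $(1,0)$.

\begin{thm}\label{thm-delta}
The number $\delta=\inf A(w)/S(w)\in(0,+\infty]$, taken over the non-trivial normalized $w\in\Val$, is greater than $1$.
\end{thm}

The positivity of $\delta$ follows from \eqref{eq-Su}. The next lemma shows that the denominators do not vanish. Its proof uses bases adapted to two filtrations, as in \cite{LXZ22}.

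\begin{lem}\label{lem-basis}
For each non-constant homogeneous $g\in R$ there is $c_g>0$ with the following property. Given $w\in\Val$ and $\epsilon>0$, there is a divisor $D=c_g\dv(g)+D'$, where $D'$ is a finite non-negative combination of divisors of homogeneous elements, such that
\[
w(D)\ge S(w)-\epsilon,\qquad w'(D)\le S(w')\ \text{ for all }w'\in\Val .
\]
In particular, if $w'\ge w$ on $R$ and $w'\ne w$, then $S(w')>S(w)$.
\end{lem}

\begin{proof}
Choose a basis $s_{\alpha,j}$ of each $R_{m,\alpha}$ adapted both to $w$ and to the filtration by powers of $g$. For a fixed large $k$ put
\[
D_m=m^{-n-1}\sum_{\alpha\in mP_k}v(\alpha/m)\sum_j\dv(s_{\alpha,j}).
\]
Then $w(D_m)\to\int_{\Sigma_k}G_wv\,dx$, which is close to $S(w)$. For any $w'$, the number $w'(D_m)$ is at most the Riemann sum of $G_{w'}v$ over $\Sigma_k\cap m^{-1}\bZ^n$. The non-negative concave functions $G$ on $\Sigma_k$ with $\int Gv\le1$ are uniformly bounded, and equicontinuous on compact subsets of the interior. So these Riemann sums converge uniformly. Thus for any $\epsilon'>0$ and $m$ large, $w'(D_m)\le(1+\epsilon')S(w')$ for all $w'$.

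Let $g$ have weight $(m_1,\alpha_1)$. Fix $b>0$ with $bm_1<1$ and put $i=\lfloor bm\rfloor$. Exactly $\dim R_{m-im_1,\alpha-i\alpha_1}$ of the $s_{\alpha,j}$ are divisible by $g^i$. So for large $k$ and $m$ we can split off from $D_m$ a multiple $2c_g\dv(g)$, with $c_g>0$ depending only on $g$. Take $D=D_m/(1+\epsilon')$.

If $w'\ge w$, we get $S(w')\ge w'(D)\ge S(w)-\epsilon+c_g(w'(g)-w(g))$. This proves the last claim.
\end{proof}

For the rest of this section we suppose that $\delta\le1$ and seek a contradiction. By \eqref{eq-twist},
\begin{equation}\label{eq-Adelta}
A(w)\ge\delta S(w)+(1-\delta)\theta(w)\qquad\text{for all }w\in\Val .
\end{equation}

\subsection{A quasi-monomial minimizer}

\begin{lem}\label{lem-min}
Equality holds in \eqref{eq-Adelta} for a quasi-monomial $w\in\Val$ that is centred at the vertex and is non-trivial on $\bC(X)^\bT$.
\end{lem}

\begin{proof}
We first show that $\delta$ is attained. This is the generic limit argument of \cite{BJ20}, phrased with an ultrafilter. Take normalized $w_j$ with $S(w_j)=1$ and $A(w_j)\to\delta$. Limits in $j$ are taken along a fixed non-principal ultrafilter, and $\bF$ denotes the corresponding ultrapower of $\bC$. An element $s\in R\otimes\bF$ is represented by a sequence $s_j$ in a finite dimensional subspace of $R$. Put $w(s)=\lim w_j(s_j)$. By \eqref{eq-izumi} this is an invariant real valuation, and $\theta(w)=0$.

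All our data are defined over a countable algebraically closed field, over which $\bF$ and $\bC$ are isomorphic. Such an isomorphism identifies $R\otimes\bF$ with $R$ and preserves $A$, $S$ and $\theta$. It therefore suffices to show that $A(w)\le\delta$ and $S(w)=1$.

By definition, $A(w)$ is the supremum of $\sum w(E_i)A(E_i)$ over log resolutions $(W,\sum E_i)$ defined over $\bF$. Such a resolution is represented by a sequence of log resolutions over $\bC$. The sum is the limit of the corresponding sums for $w_j$, each of which is at most $A(w_j)$. Hence $A(w)\le\delta$.

By \eqref{eq-izumi}, the functions $G_{w_j}$ are bounded by $C(1+|y|)$. They converge locally uniformly in the interior of $\Sigma$ to a concave function $G$. The definition of the concave transform gives $G\ge G_w$. Now consider the usual unweighted invariants $S(L_k;\cdot)$ and $S_m(L_k;\cdot)$ on the projective klt pair given by $\bar X$ and the closure of $\Delta$. By \cite[Section 5]{BL22}, for each $\epsilon>0$ and all sufficiently divisible $m$, we have
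\[
S(L_k;\cdot)\le S_m(L_k;\cdot)+\epsilon A(\cdot)
\]
on all valuations of finite log discrepancy. A sequence of bases adapted to the $w_j$ defines a basis adapted to $w$, so $S_m(L_k;w_j)\to S_m(L_k;w)$. Letting $m\to\infty$ and $\epsilon\to0$ gives $\int_{\Sigma_k}G\le\int_{\Sigma_k}G_w$ for every $k$. Hence $G=G_w$ almost everywhere, and $S(w)=1$.

So $w$ attains $\delta$. It is non-trivial and normalized, hence non-trivial on $\bC(X)^\bT$. Twist it by $(a,\chi)$ with $a$ large. It is then centred at the vertex and still gives equality in \eqref{eq-Adelta}.

By \cite[Theorem 1.1]{Xu20}, the log canonical threshold of the graded sequence of valuation ideals of $w$ is computed by a quasi-monomial valuation $w'$. After rescaling, $w'\ge w$ and $A(w')\le A(w)$. Define
\[
w''\Big(\sum s_{m,\alpha}\Big)=\min w'(s_{m,\alpha}).
\]
This is the restriction, along the smooth action map $\hat\bT\times\cC\to\cC$, of the Gauss extension of $w'$. So $w''$ is invariant and quasi-monomial, and $A(w'')\le A(w')$. Also $w''\ge w$. Since $0<\delta\le1$, \eqref{eq-Adelta} forces $S(w'')\le S(w)$. By Lemma \ref{lem-basis}, $w=w''$.
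\end{proof}

\subsection{The special test configuration}

Let $w$ be as in Lemma \ref{lem-min}. Choose an equivariant log resolution $(W,E)$ of $(\cC,\Delta_\cC)$ on which $w$ is monomial, with $\bQ$-linearly independent weights, at the generic point of a stratum of $E$. Let $\sigma\subset\Val$ be the simplicial cone of monomial valuations at that point.

\begin{lem}\label{lem-complement}
All valuations in a neighbourhood of $w$ in $\sigma$ satisfy the hypotheses of Theorem \ref{thm-XZ}.
\end{lem}

\begin{proof}
The argument follows \cite[Section 3]{LXZ22}. Write $W$ as the blow-up of an invariant ideal $\fa\subsetneq R$. Choose a homogeneous $g\in\fa$ with $w(g)=w(\fa)$, and take $D$ from Lemma \ref{lem-basis}. Log canonicity of invariant ideals can be tested on invariant valuations. So \eqref{eq-Adelta} and Bertini's theorem show that
\[
\Big(\cC,\ \Delta_\cC+\delta D+\tfrac{1-\delta}{m_0}\dv(b)\Big)
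\]
is lc for a general $b\in R_{m_0,0}$. The log discrepancy of $w$ for this pair is at most $\epsilon$. Decrease the coefficients slightly. We obtain a fixed rational $c>0$ and, for each $\epsilon>0$, a $\bQ$-divisor $\Gamma_\epsilon\ge c\,\dv(g)$ such that $(\cC,\Delta_\cC+\Gamma_\epsilon)$ is klt and its log discrepancy function $a_\epsilon$ satisfies $a_\epsilon(w)<2\epsilon$.

On $\sigma$ the function $a_\epsilon$ is convex and homogeneous, and $0\le a_\epsilon\le A$. It is therefore Lipschitz on a conical neighbourhood of $w$, uniformly in $\epsilon$. Given $\epsilon'>0$, Diophantine approximation \cite[Lemma 2.7]{LX18} provides integral points $w_i\in\sigma$ whose positive span contains $w$, and numbers $q_i>0$ with $|w_i-q_iw|<\epsilon'$. Then $a_\epsilon(w_i)\le2q_i\epsilon+C\epsilon'$. Each $w_i$ is a positive integer multiple of $\ord_{F_i}$ for a prime divisor $F_i$. Choosing first $\epsilon'$ and then $\epsilon$, we can make all $a_\epsilon(F_i)$ as small as we wish.

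By \cite{BCHM10} there is a $\bQ$-factorial model $\cC'$, of Fano type over $\cC$, that extracts exactly the $F_i$. Let $\Delta'$ be the strict transform of $\Delta_\cC+c\,\dv(g)$ and put $F=\sum F_i$. Run a $-(K_{\cC'}+\Delta'+F)$-MMP over $\cC$. It ends with a model $\cC''$ on which the transform of this divisor is semiample. The crepant pull-back of $\Delta_\cC+\Gamma_\epsilon$ shows that $(\cC'',\Delta''+(1-\max_ia_\epsilon(F_i))F'')$ is klt. The coefficients of $\Delta''$ lie in a fixed finite set. By the ACC for log canonical thresholds \cite{HMX14}, $(\cC'',\Delta''+F'')$ is lc once the $a_\epsilon(F_i)$ are small enough.

Add a general member of the semiample $\bQ$-linear system and push forward to $\cC$. This gives $\Gamma\ge c\,\dv(g)$ with $(\cC,\Delta_\cC+\Gamma)$ lc. By the negativity lemma every $F_i$ is an lc place. By convexity, so is $w$.

Finally, replace the summand $c\,\dv(g)$ of $\Gamma$ by $c\,\dv(g')$ for a general $g'\in\fa$. The pair stays lc, and $w$ stays an lc place because $w(g')\ge w(g)$. The moving part of $\dv(g')$ on $W$ is ample and contains no stratum of $E$. The log discrepancy function of the new pair is non-negative. It is linear near $w$ in $\sigma$, since the weights of $w$ are $\bQ$-linearly independent. So it vanishes near $w$.
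\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-delta}]
By Theorem \ref{thm-XZ}, $\gr_wR$ is generated by the initial forms of finitely many homogeneous elements. Each $R_{m,\alpha}$ has a basis adapted to $w$ that consists of monomials in these elements. For $w'\in\sigma$ near $w$, the generators have the same leading terms on $W$ for $w'$ as for $w$. So the same bases are adapted to $w'$, and their values are linear in $w'$. Hence $A-S$ is linear near $w$. Moreover
\begin{equation}\label{eq-beta}
(A-S)(w)\le0,
\end{equation}
because $A-S$ is invariant under twisting and $\delta\le1$.

Let $w'$ be a rational point of $\sigma$ near $w$, rescaled to be integral. It is non-trivial on $\bC(X)^\bT$. By Lemma \ref{lem-complement} and Theorem \ref{thm-XZ}, the Rees algebra
\[
\cR=\bigoplus_{i\in\bZ}\tau^{-i}\{s\in R:w'(s)\ge i\}
\]
defines a degeneration of $(\cC,\Delta_\cC)$ with klt central fibre. Using the grading by $m$, put $\cX={\rm Proj}\,\cR$ and $\cY={\rm Spec}\,\cR_0$. We check that this is a special test configuration.

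The variety $\cX$ is the quotient of an open subset of ${\rm Spec}\,\cR$ by a $\bC^*$-action with finite stabilizers. This action is free for $\tau\ne0$. It is generically free for $\tau=0$, because $\gr_{w'}R_\ell\ne0$. It is thus free in codimension one, and inversion of adjunction on ${\rm Spec}\,\cR$ shows that $(\cX,\Delta_\cX+X_0)$ is plt. So $(X_0,\Delta_0)$ is klt. The divisor $X_0$ is irreducible and principal, so $-(K_\cX+\Delta_\cX)$ is $\bQ$-linearly equivalent to a positive multiple of the relatively ample class of the Proj. Since $\gr_{w'}R$ is a normal domain, $Y_0$ is normal and $H^0(X_0,\mathcal O)=H^0(Y_0,\mathcal O)$. The $\bT$-weights are unchanged, so $\xi$ is a Reeb vector on $Y_0$.

The restriction of $\ord_{X_0}$ to $\bC(X)$ is $w'_X$. Therefore
\[
F^iR_m=\{s:\ w'_X(s)-mA_{X,\Delta}(w'_X)\ge i\},
\]
and \eqref{eq-wX} gives $\Fut=\mathbb W(\xi)\,(A-S)(w')$. As $w'$ is non-trivial on $\bC(X)^\bT$, the weights $(m,\alpha,i)$ of $\gr_{w'}R$ span a lattice of rank $r+2$. So $\bT\times\bC^*$ acts on $X_0$ with finite kernel, and $(A-S)(w')>0$ by \eqref{eq-K}.

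A linear function that is positive at all rational points near $w$ is positive at $w$. This contradicts \eqref{eq-beta}.
\end{proof}

By Theorem \ref{thm-delta} and \eqref{eq-Su}, there is $\epsilon_0\in(0,1)$ such that
\begin{equation}\label{eq-open}
\|u-v\|\le\epsilon_0\quad\Longrightarrow\quad S_u(w)\le(1-\epsilon_0)A(w)\ \text{ for all normalized }w\in\Val .
\end{equation}

\section{Uniform properness of the Ding energy}\label{sec-proper}

Call a weight $u\ge0$ on $P$ \emph{balanced} if $\int u\,d\nu=1$ and $\int y\,u\,d\nu=0$. For such $u$, the Ding energy $\cD_u=\cL-E_u$ is invariant under $\bT$ and under adding constants, by (E2). Call a balanced weight \emph{admissible of level $k$}, where $k\ge k_0$ is an integer, if
\[
u=(k-\la y,\chi\ra)_+^{k-1}\,g(y)
\]
with $g$ smooth and positive on $P_k$.

\begin{prop}\label{prop-compact}
Let $u$ be admissible of level $k$, with $\|u-v\|\le\epsilon_0$. There are $c\in(0,1)$ and $C>0$ such that, for all $\vphi\in\cH_k$,
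\begin{equation}\label{eq-proper}
\cD_u(\vphi)\ge c\Big(\inf_{\eta\in\ft}\sup(\vphi^\eta-\psi_k)-E_u(\vphi)\Big)-C\ge-C .
\end{equation}
Moreover, for every $p$, the integral $\int_Xe^{-p(\vphi-\psi_k)}e^{-\psi_k}$ is bounded on each subset $\{\vphi\le\psi_k+C',\ E_u(\vphi)\ge-C'\}$ of $\cH_k$.
\end{prop}

\begin{proof}
We use a variant of the fibration construction in \cite{HL23}. The group $\bG=(\bT\times GL_k)/\bC^*$ acts on $Z=Z_k$ and has centre $\bT$. By \eqref{eq-sections}, the anticanonical sections of $Z$ of degree $m$ and weight $\alpha$ form the space
\[
R_{m,\alpha}\otimes{\rm Sym}^{mk-\la\alpha,\chi\ra}\bC^k .
\]
So the moment polytope is $P_k$, and $g$ times the Duistermaat-Heckman measure of $Z$ is proportional to $u\nu$. In particular the weighted barycentre is $0$.

On the chart $\{z_1\ne0\}\cong X\times\bC^{k-1}$, a $\bG$-invariant divisorial valuation is the Gauss extension of a $\bT$-invariant valuation of $\bC(X)$. Indeed, invariance under diagonal matrices makes it monomial in the $z_i/z_1$, and invariance under permutations makes their values zero. The valuation of $\bC(X)$ extends to ${\rm Frac}\,R$, and a twist by a large multiple of $(a,\chi)$, with $a$ large, lies in $\Val$. So after twisting we may assume that it is $w_X$ for a normalized $w\in\Val$. Its Gauss extension is then centred in the chart. It has log discrepancy $A(w)$, and its $S_g$-invariant is $S_u(w)$ by the description of the sections above. By \eqref{eq-open}, Theorem \ref{thm-HL} applies.

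For $\vphi\in\cH_k$ put
\[
\Phi(x,z)=\vphi^{-t\chi}(x)+kt,\qquad t=\log|z|^2 .
\]
This is psh in $(x,t)$ and non-decreasing in $t$. It defines a $T\times U(k)$-invariant psh metric on $-(K_Z+\Delta_Z)$. The metric is bounded, because Fubini-Study metrics on $L_k$ correspond to Fubini-Study metrics on $Z$. It restricts to $\vphi$ on the fibre over $[1:0:\dots:0]$. For smooth $\vphi$, its curvature along that fibre is
\[
\sddb\vphi+(k-\la\mu_\vphi,\chi\ra)\,\omega_{\mathbb P^{k-1}} .
\]
By $U(k)$-invariance, and up to fixed factors, the measures $\MA_g(\Phi)$ and $e^{-\Phi}$ are the products of $\MA_u(\vphi)$ and $e^{-\vphi}$ with the Fubini-Study volume of the base. So the energies and the Ding energies of $\Phi$ and $\vphi$ agree up to constants. By decreasing approximation the same holds for all $\vphi\in\cH_k$.

Since $J_g(\Phi)\ge\sup(\vphi-\psi_k)-E_u(\vphi)-C$ and $E_u$ is $\bT$-invariant, we get the first inequality in \eqref{eq-proper}. The second holds because $E_u(\vphi)\le\sup(\vphi-\psi_k)$. The last assertion is the uniform Skoda integrability of metrics of bounded energy on $Z$ \cite[Proposition 1.4]{BBEGZ}.
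\end{proof}

Next we fix the action of $\bT$, in a way that does not degenerate as $k\to\infty$.

\begin{lem}\label{lem-gauge}
There is a constant $C$, independent of $k$, with the following property. Every smooth $\vphi\in\cH_k$ can be replaced by some $\vphi^\eta+a$ so that
\begin{equation}\label{eq-gauge}
\vphi\le\psi\ \text{ on }K,\qquad\int\big(\Pi_j(\vphi^{\eta'})-\psi\big)\,d\lambda\ge-C\quad\text{for all }\eta'\in\ft,\ j\ge k_0 .
\end{equation}
\end{lem}

\begin{proof}
For $y\in\ft^*$ put $\hat\vphi_y=\inf_\eta(\vphi^\eta-\la y,\eta\ra)$. By Kiselman's principle this is psh or identically $-\infty$. It is concave in $y$, and pulling back by $e^\eta$ adds $\la y,\eta\ra$ to it. We have $\vphi=\sup_{y\in P_k}\hat\vphi_y$, the supremum at $x$ being attained at $y=\mu_\vphi(x)$.

The concave function $a(y)=\int(\hat\vphi_y-\psi)\,d\lambda$ is finite near $0$. Indeed, a section $s\in R_{m,\alpha}$ with $\alpha/m\in P_k$ gives $\hat\vphi_{\alpha/m}\ge m^{-1}\log|s|^2-C_s$. After acting by $\bT$ and adding a constant, we may therefore assume that $a(y)\le a(0)=0$ for all $y$.

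For $y\in P_k$, the metric $\hat\vphi_y$ has slope at most $\max(k_0,\la y,\chi\ra)\le\la y,\chi\ra+C$. By \eqref{eq-sup},
\[
\hat\vphi_y\le\psi+C_1\la y,\chi\ra+C_2\quad\text{on }K,
\]
with $C_1,C_2$ independent of $y$ and $k$. Hence $\vphi^{-C_1\chi}-C_2\le\psi$ on $K$, and we take this as the new $\vphi$. Its transform at $y=0$ is the old $\hat\vphi_0$ minus $C_2$. This transform lies below every $\Pi_j(\vphi^{\eta'})$, which gives the second inequality.
\end{proof}

The strictly convex functions $\eta\mapsto\int_{P_k}e^{-\la y,\eta\ra}d\nu$ converge to $\mathbb W$ uniformly near $\xi$, and $\xi$ is a critical point of $\mathbb W$ by \eqref{eq-bary}. So for large $k$ they have critical points $\xi_k\to\xi$. Let $v_k$ be the balanced weight on $P_k$ proportional to $e^{-\la y,\xi_k\ra}$. Then $v_k\to v$ locally uniformly. From now on $k$ is a large integer, and \emph{constants without the index $k$ do not depend on $k$}.

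\begin{prop}[Uniform properness]\label{prop-uniform}
There are an admissible weight $u_0$, of some level $k_1$, and constants $c,C>0$ with the following property. If $\vphi\in\cH_k$ is smooth and satisfies \eqref{eq-gauge}, and $e=-E_{u_0}(\Pi_{k_1}\vphi)$, then
\[
\cD_{v_k}(\vphi)\ge\frac c4\,e-C,\qquad\cL(\vphi)\ge-e-C .
\]
\end{prop}

\begin{proof}
Let $v'$ be a positive continuous balanced weight with $\|v'\|<\infty$, and let $t\in(0,1)$. We claim that there are admissible weights $u$ with $(1-t)u<v'$ and with $\|u-v'\|$ arbitrarily small. First choose $u'\le v'$ of the required form, of high level, with $\|u'-v'\|$ small. Then multiply it by $1+(a+\la y,\eta\ra)b(y)$, where $b\ge0$ is a fixed bump function near $0$. The balancing conditions form a linear system for $(a,\eta)$. Its matrix is close to a fixed positive definite matrix and its right-hand side is small. So $(a,\eta)$ is small, which proves the claim.

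Choose $u_0$ with $u_0<2v$ and $\|u_0-v\|\le\epsilon_0/2$. Let $c$ be its constant in \eqref{eq-proper}. Now apply the claim to $v'=2v-u_0$. We get an admissible $u_1$, of level $k_2$, with $(1-c/2)u_1<v'$ and $\|u_1-v\|\le\epsilon_0$. Both $u_0$ and $u_1$ have compact support. So for large $k$,
\begin{equation}\label{eq-split}
2v_k=u_0+\Big(1-\frac c2\Big)u_1+\frac c2\,r_k\quad\text{on }P_k,
\end{equation}
where $r_k$ is continuous, positive and balanced.

We estimate the three Ding energies. By Lemma \ref{lem-cut}(2), the monotonicity of $\cL$, \eqref{eq-proper} and \eqref{eq-gauge},
\[
\cD_{u_0}(\vphi)\ge\cD_{u_0}(\Pi_{k_1}\vphi)\ge ce-C,\qquad\cD_{u_1}(\vphi)\ge\cD_{u_1}(\Pi_{k_2}\vphi)\ge-C .
\]
Since $\cD_{u_0}(\Pi_{k_1}\vphi)\ge-C$, we also have $\cL(\vphi)\ge\cL(\Pi_{k_1}\vphi)\ge-e-C$. By \eqref{eq-extend}, $E_{r_k}(\vphi)\le C_0$. So $\cD_{r_k}(\vphi)\ge-e-C$. Adding these according to \eqref{eq-split} gives $2\cD_{v_k}(\vphi)\ge ce-\frac c2e-C$.
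\end{proof}

\begin{prop}\label{prop-weak}
There are $p>1$ and $C>0$ such that, for all large $k$, the equation
\begin{equation}\label{eq-k}
\MA_{v_k}(\vphi_k)=\frac{e^{-\vphi_k}}{\int e^{-\vphi_k}}
\end{equation}
has a solution $\vphi_k\in\cH_k$ with the following properties:
\begin{enumerate}
\item[(1)] $\vphi_k\le\psi$ on $\{\rho<0\}$, and $|\cL(\vphi_k)|\le C$;
\item[(2)] the density of $e^{-\vphi_k}$ has $L^p$ norm at most $C$;
\item[(3)] $\int(\Pi_{k_1}\vphi_k-\psi)\,d\lambda\ge-C$.
\end{enumerate}
\end{prop}

\begin{proof}
By (E3) and (E4), the infimum of $\cD_{v_k}$ over $\cE^1$ equals its infimum over smooth metrics. It is at most $\cL(\psi_k)$, which is bounded above because $\psi_k=\psi$ on $\{\rho\le-1\}$. Take a smooth minimizing sequence satisfying \eqref{eq-gauge}. Along it, Proposition \ref{prop-uniform} gives $e\le C$ and $\cL\ge-C$. By \eqref{eq-extend} we have $E_{v_k}\le C_0$, so $\cL\le C$. Also $E_{v_k}=\cL-\cD_{v_k}\ge-C$.

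For a member $\vphi$ of the sequence we have $e^{-\vphi}\le e^{-\Pi_{k_1}\vphi}$. By \eqref{eq-measure}, the density of $e^{-\psi_{k_1}}$ lies in some $L^{p_0}$ with $p_0>1$. The last part of Proposition \ref{prop-compact} and H\"older's inequality then bound the density of $e^{-\vphi}$ in $L^p$ for $p=(p_0+1)/2$.

So a subsequence converges to some $\vphi_k\in\cE^1$, and $\cL$ converges along it. By (E3), $\vphi_k$ is a minimizer and solves \eqref{eq-k}. Properties (1) and (2) pass to the limit, and $\vphi_k$ is bounded by (E1) and (E4). After taking a further subsequence, the metrics $\Pi_{k_1}\vphi$ converge to a psh metric on $L_{k_1}$ lying below $\vphi_k$. This and \eqref{eq-gauge} give (3).
\end{proof}

\section{Uniform a priori estimates}\label{sec-est}

\subsection{Differential inequalities}

There are rational numbers $c_i>0$ for which $L_{k_0}-\sum c_iE_i$ is ample on $M$. We can therefore choose invariant norms with $|s_i|\le1$ such that
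\[
\psi_*=\psi+\sum c_i\log|s_i|^2
\]
satisfies $\sddb\psi_*=\omega_M$ on $X^\circ$, where $\omega_M$ is a K\"ahler form on $M$. Let $V$ be the holomorphic $(1,0)$ vector field generated by $\xi_k$, normalized so that $Vh=\frac d{dt}\big|_{t=0}h\circ e^{t\xi_k}$ for $T$-invariant functions $h$. These fields are uniformly bounded in $C^1(M)$. Since each $E_i$ is invariant, $V\log|s_i|^2$ is smooth on $M$. Hence the moment map of $\psi_*$ is bounded, and
\begin{equation}\label{eq-tangent}
\big|V\log(|s_i|^2+\epsilon)\big|+\big|V\bar V\log(|s_i|^2+\epsilon)\big|\le C\quad\text{for all }\epsilon>0 .
\end{equation}

\begin{lem}\label{lem-ineq}
Let $\omega$ be an invariant K\"ahler metric on an invariant open subset of $M$. Let $f$ be an invariant real function with $\nabla^{1,0}f=V$, and write $\omega^n=e^{f+F}\omega_M^n$. Put $\Delta_f=\Delta_\omega-V$, $q=|V|^2_\omega=Vf$ and $\tau=\tr_{\omega_M}\omega$. Then
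\begin{align}
\Delta_ff&=VF+\dv_{\omega_M}V,\label{eq-i}\\
\Delta_f\log q&\ge(V\bar VF-C)/q\quad\text{where }q>0,\label{eq-ii}\\
\Delta_f\log\tau&\ge\Delta_{\omega_M}F/\tau-C\,\tr_\omega\omega_M-C,\label{eq-iii}
\end{align}
where $C$ depends only on $\omega_M$ and on the $C^1$ norm of $V$.
\end{lem}

\begin{proof}
The first identity is the Lie derivative of the equation along $V$. For the second, use the inequality $\Delta_\omega\log q\ge-\Ric_\omega(V,\bar V)/q$, valid for any holomorphic vector field, together with $V\bar Vf=Vq$. For the third, the Aubin-Yau inequality gives
\[
\Delta_\omega\log\tau\ge\Delta_{\omega_M}(f+F)/\tau-C\,\tr_\omega\omega_M .
\]
Moreover $\Delta_{\omega_M}f=\tr_{\omega_M}({\rm Lie}_V\omega)\ge V\tau-C\tau$.
\end{proof}

\subsection{Regularity for fixed $k$}

Put $U=\psi_k-\psi_*$. This function is at least $-\sum c_i\log|s_i|^2\ge0$, so it tends to $+\infty$ at the boundary of $X^\circ$ in $M$.

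\begin{prop}\label{prop-reg}
The form $\omega_k=\sddb\vphi_k$ is a smooth K\"ahler metric on $X^\circ$. There is $\Lambda_0$, independent of $k$, such that
\[
\tr_{\omega_M}\omega_k\le C_ke^{\Lambda_0U},\qquad|V|^2_{\omega_k}\le C_k .
\]
\end{prop}

\begin{proof}
We regularize the equation as in \cite[Appendix B]{BBEGZ}. By (E4), choose smooth psh metrics $\psi_k+h_\epsilon$ decreasing to $\vphi_k$. Write $e^{-\psi_k}$ in the form \eqref{eq-measure}. For small rational $\epsilon>0$, solve on $M$
\[
e^{-f}\omega^n=c_\epsilon\,e^{-h_\epsilon}\prod_i(|s_i|^2+\epsilon)^{a_i}\,dV,\qquad\omega=\sddb\psi_k+\epsilon\omega_M+\sddb b,\quad\sup b=0 .
\]
Here $f=\la\mu_{\psi_k}+\epsilon\mu_{\psi_*},\xi_k\ra+Vb$, and $c_\epsilon$ makes the masses equal. This is a Calabi-Yau equation with exponential weight in a K\"ahler class, and it has a smooth invariant solution \cite{Zhu00,BWN14}.

The image of a moment map depends only on the equivariant class. So $f$, $Vb$ and $Vh_\epsilon$ are bounded by $C_k$, uniformly in $\epsilon$. The functions $h_\epsilon$ are bounded by $C_k$, and the right-hand sides are bounded in some $L^{p'}$ with $p'>1$. Hence $|b|\le C_k$ by \cite{DP10}. We write $h=h_\epsilon$ and use the notation of Lemma \ref{lem-ineq}.

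{\it Laplacian estimate.} Put $g=\sum_{a_i<0}|a_i|\log(|s_i|^2+\epsilon)$. Since these $|a_i|$ are less than $1$, we have $\sddb g\ge-C\omega_M$ with $C$ independent of $k$. So on $X^\circ$
\[
\beta=\sddb(h+U+g)+(C+1)\omega_M\ge0 .
\]
The terms of $F$ with $a_i>0$ are quasi-psh, uniformly in $\epsilon$. Therefore
\[
\Delta_{\omega_M}F\ge-\tr_{\omega_M}\beta-C_k\ge-\tau\,\tr_\omega\beta-C_k .
\]
Also $\Delta_\omega(b+U)\le n-\tr_\omega\omega_M$. By \eqref{eq-iii} and \eqref{eq-tangent} there is $\Lambda>1$, independent of $k$, such that
\[
Q=\log\tau+h+U+g-\Lambda(b+U)\quad\text{satisfies}\quad\Delta_fQ\ge\tr_\omega\omega_M-C_k-C_k/\tau .
\]
The function $Q$ attains its maximum in $X^\circ$. At that point either $\tau\le1$, or $\tr_\omega\omega_M\le C_k$ and hence
\[
\tau\le n(\tr_\omega\omega_M)^{n-1}e^{f+F}\le C_ke^{-g}.
\]
In both cases $Q\le C_k$. Since $-g\le U/\min c_i$, we get $\tau\le C_ke^{\Lambda_0U}$ with $\Lambda_0=\Lambda+1/\min c_i$.

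{\it Estimate along $V$.} By \eqref{eq-tangent}, $V\bar VF\ge-V\bar Vh-C_k$. The form $\sddb(\psi_k+h)$ is semipositive, so
\[
V\bar Vh\le q\,\tr_\omega\sddb(\psi_k+h)\le q\big(\Delta_\omega(h-b)+n\big).
\]
By \eqref{eq-i}, $|\Delta_ff|\le C_k$, so $\Delta_f(f^2)\ge2q-C_k$. Together with \eqref{eq-ii} this gives
\[
\Delta_f(\log q+h-b+f^2)\ge2q-C_k-C_k/q .
\]
The maximum principle on $M$ yields $q\le C_k$.

Now let $\epsilon\to0$. A subsequence of the functions $b$ converges in $C^{1,\alpha}_{\rm loc}(X^\circ)$. The limit defines an element of $\cH_k$ whose measure $\MA_{v_k}$ is the right-hand side of \eqref{eq-k}. By (E3) this element is $\vphi_k$, up to a constant. So $\vphi_k$ has locally bounded Laplacian on $X^\circ$, and its Monge-Amp\`ere density is positive and H\"older continuous there. It is $C^{2,\alpha}$ by \cite{Wan12}, and smooth by Schauder estimates. Both bounds pass to the limit.
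\end{proof}

Put $f_k=\la\mu_{\vphi_k},\xi_k\ra$. By Proposition \ref{prop-weak}(1), equation \eqref{eq-k} now reads
\begin{equation}\label{eq-ksmooth}
e^{-f_k}\omega_k^n=\gamma_ke^{-\vphi_k}\quad\text{on }X^\circ,\qquad C^{-1}\le\gamma_k\le C .
\end{equation}
In particular $\Ric(\omega_k)+\sddb f_k=\omega_k$. By (E1), $\mu_{\vphi_k}$ takes values in $P_k$. The function $B=\vphi_k-\psi_*$ is bounded below, tends to $+\infty$ at the boundary of $X^\circ$ in $M$, and satisfies
\begin{equation}\label{eq-B}
\Delta_{f_k}B\le-\tr_{\omega_k}\omega_M-f_k+C .
\end{equation}

\begin{prop}\label{prop-scal}
On $X^\circ$ we have $|V|^2_{\omega_k}\le f_k+n$. Equivalently, $\omega_k$ has non-negative scalar curvature.
\end{prop}

\begin{proof}
The Lie derivative of \eqref{eq-ksmooth} along $V$ gives $\Delta_{f_k}f_k=-f_k$. So
\[
\Scal:=\tr_{\omega_k}\Ric(\omega_k)=n+f_k-|V|^2_{\omega_k},
\]
and this is bounded by Proposition \ref{prop-reg}. The Bochner formula gives the soliton identity $\Delta_{f_k}\Scal=\Scal-|\Ric|^2\le\Scal$. For $\epsilon>0$, the function $\Scal+\epsilon B$ attains its minimum in $X^\circ$. At that point $0\le\Scal+\epsilon C_k$, by \eqref{eq-B}. Hence $\Scal+\epsilon B\ge-\epsilon C_k+\epsilon\inf B$ everywhere. Let $\epsilon\to0$.
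\end{proof}

\subsection{Estimates independent of $k$}

\begin{prop}\label{prop-C0}
{\rm(1)} For each integer $j\ge k_1$ there is $C_j$ such that $\vphi_k\ge\psi_j-C_j$ for all large $k\ge j$.

{\rm(2)} On each compact subset of $X$, the functions $\vphi_k-\psi$ and $f_k$ are bounded uniformly in $k$.

{\rm(3)} After enlarging $C_j$, we have $\la\mu_{\vphi_k},\chi\ra\ge j-C_j/(\rho+1)$ on $X^\circ\cap\{\rho\ge0\}$.
\end{prop}

\begin{proof}
(1) By Lemma \ref{lem-cut}, $\MA(\Pi_j\vphi_k)$ is the restriction of $\MA(\vphi_k)$ to a set on which $\mu_{\vphi_k}\in P_j$. On this set $f_k\le C_j$, so
\[
\MA(\Pi_j\vphi_k)\le C_je^{-\vphi_k}.
\]
By Proposition \ref{prop-weak}(2) and (E4), ${\rm osc}(\Pi_j\vphi_k-\psi_j)\le C_j$. By Proposition \ref{prop-weak}(3), $\sup(\Pi_j\vphi_k-\psi_j)\ge-C$. Finally $\vphi_k\ge\Pi_j\vphi_k$.

(2) The lower bounds follow from (1) and Proposition \ref{prop-scal}. Choose $C'$ so large that $K'=\{\rho\le-C'\}$ and all the sets $e^{\xi_k}K'$ lie in $\{\rho<0\}$. By convexity, (1) and Proposition \ref{prop-weak}(1),
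\[
f_k\le\vphi_k^{\xi_k}-\vphi_k\le\psi^{\xi_k}-\psi+C\le C\quad\text{on }K'\cap X^\circ .
\]
The flow $e^{t\xi_k}$ preserves $X^\circ$. Along it, the derivative of $f_k+n$ is $|V|^2_{\omega_k}\le f_k+n$, and the derivative of $\vphi_k^{t\xi_k}$ is $f_k$. So $f_k$ and $\vphi_k-\psi$ are bounded above on $e^{t\xi_k}K'\cap X^\circ$, in terms of $t\geq0$. Since $\xi_k$ converges to the Reeb vector $\xi$, any compact set lies in $e^{t\xi_k}K'$ for a fixed $t$ and all large $k$. The upper bound for $\vphi_k$ extends across $X\setminus X^\circ$ by plurisubharmonicity.

(3) Let $x\in X^\circ$ with $t=\rho(x)+1\ge1$. By \eqref{eq-psi} and Proposition \ref{prop-weak}(1), $\vphi_k^{-t\chi}\le\psi-k_0t+C_0$ at $x$. By (1), $\vphi_k\ge\psi+(j-k_0)t-C_j$ at $x$. Convexity gives
\[
t\la\mu_{\vphi_k},\chi\ra\ge\vphi_k-\vphi_k^{-t\chi}\ge jt-C_j .\qedhere
\]
\end{proof}

\begin{prop}\label{prop-C2}
There are $\Lambda,C>0$ such that $\tr_{\omega_M}\omega_k\le Ce^{\Lambda(\vphi_k-\psi_*)}$ on $X^\circ$. Consequently, on compact subsets of $X^\circ$, the metrics $\omega_k$ are uniformly equivalent to $\omega_M$ and the functions $\vphi_k-\psi$ are bounded in every $C^l$ norm.
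\end{prop}

\begin{proof}
Apply Lemma \ref{lem-ineq} to $\omega_k$. By \eqref{eq-ksmooth}, $\sddb F=\Ric(\omega_M)-\omega_k$ on $X^\circ$. Since $1/\tau\le\tr_{\omega_k}\omega_M$, this gives $\Delta_{\omega_M}F/\tau\ge-1-C\,\tr_{\omega_k}\omega_M$. By \eqref{eq-iii} and \eqref{eq-B}, for a large $\Lambda>\Lambda_0$ independent of $k$,
\[
\Delta_{f_k}(\log\tau-\Lambda B)\ge\tr_{\omega_k}\omega_M+\Lambda f_k-C .
\]
By Proposition \ref{prop-reg} and the inequality $\Lambda>\Lambda_0$, the function $\log\tau-\Lambda B$ attains its maximum in $X^\circ$. As $f_k\ge-n$, both $\tr_{\omega_k}\omega_M$ and $f_k$ are bounded at that point. There we have
\[
\tau\le Ce^F\le C\prod_i|s_i|^{-2}\le Ce^{\Lambda B},
\]
where we used \eqref{eq-measure} and the bound $\vphi_k\ge\psi-C$ from Proposition \ref{prop-C0}(1). This proves the first claim.

Proposition \ref{prop-C0}(2) now bounds $\omega_k$ from above on compact subsets of $X^\circ$, and \eqref{eq-ksmooth} bounds it from below. The density in \eqref{eq-ksmooth} is then bounded in $C^\alpha_{\rm loc}$. The higher estimates follow from \cite{Wan12} and Schauder theory.
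\end{proof}

\section{The limit and its completeness}\label{sec-limit}

\begin{proof}[Proof of Theorem \ref{thm-main}]
By Propositions \ref{prop-C0} and \ref{prop-C2}, a subsequence of the $\vphi_k$ converges smoothly on $X^\circ$. The limit $\vphi$ extends to a locally bounded psh metric on $L$, and $\omega=\sddb\vphi$ is K\"ahler on $X^\circ$. After adding a constant to $\vphi$, \eqref{eq-ksmooth} becomes \eqref{eq-shrinker}. By Proposition \ref{prop-C0}(2), $f=\la\mu_\vphi,\xi\ra$ is bounded near every point of $X$. Proposition \ref{prop-scal} gives $\Scal\ge0$ and $|\nabla^{1,0}f|^2\le f+n$.

By Proposition \ref{prop-C0}(3), $\la\mu_\vphi,\chi\ra\to+\infty$ as $\rho\to+\infty$. Since $\mu_\vphi$ takes values in $P$ and $\xi$ is a Reeb vector, $f\to+\infty$ as well. This proves (1). The function $\sqrt{f+n+1}$ has bounded gradient, so $f$ is bounded along any path of finite length in $X^\circ$. Such a path therefore stays in a compact subset of $X$. Thus $\omega$ is complete at infinity.

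Let $u$ be a continuous function with compact support on $P$. For large $k$ we have $\int u(\mu_{\vphi_k})\MA(\vphi_k)=\int u\,d\nu$, by (E1). By Proposition \ref{prop-C0}(3), the integrands are supported in a fixed compact subset of $X$. On that set $\MA(\vphi_k)\le Ce^{-\psi}$. Dominated convergence gives $(\mu_\vphi)_*\MA(\vphi)=\nu$, which is (2).

It remains to show that $\vphi$ is continuous. By Proposition \ref{prop-C0}(1) and what we just proved, Lemma \ref{lem-cut}(1) applies to $\vphi$ for every $j\ge k_1$. It shows that $\Pi_j\vphi\in\cH_j$ and
\[
\MA(\Pi_j\vphi)\le C_je^{-\vphi}\le C_j'e^{-\psi}.
\]
By (E4), $\Pi_j\vphi$ is continuous. On a given relatively compact open subset of $X$ the moment map $\mu_\vphi$ is bounded, because $f$ is. So for large $j$ the psh metrics $\Pi_j\vphi$ and $\vphi$ agree almost everywhere on that subset, and hence everywhere on it.
\end{proof}

\begin{rem}
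Sections \ref{sec-proper} to \ref{sec-limit} use K-polystability only through \eqref{eq-bary} and the inequality $\delta>1$. The conclusion of Theorem \ref{thm-main} therefore holds whenever these two conditions hold. If $\dim\bT=n$, there are no non-trivial normalized valuations, and \eqref{eq-bary} alone is enough.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BCCD24} R. Bamler, C. Cifarelli, R. Conlon, A. Deruelle, A new complete two-dimensional shrinking gradient K\"ahler-Ricci soliton, Geom. Funct. Anal. {\bf 34} (2024).

\bibitem{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties, J. Reine Angew. Math. {\bf 751} (2019).

\bibitem{BWN14} R. Berman, D. Witt Nystr\"om, Complex optimal transport and the pluripotential theory of K\"ahler-Ricci solitons, arXiv:1401.8264.

\bibitem{BCHM10} C. Birkar, P. Cascini, C. Hacon, J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. {\bf 23} (2010).

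\bibitem{BJ20} H. Blum, M. Jonsson, Thresholds, valuations, and K-stability, Adv. Math. {\bf 365} (2020).

\bibitem{BL22} H. Blum, Y. Liu, Openness of uniform K-stability in families of $\bQ$-Fano varieties, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 55} (2022).

\bibitem{BLXZ23} H. Blum, Y. Liu, C. Xu, Z. Zhuang, The existence of the K\"ahler-Ricci soliton degeneration, Forum Math. Pi {\bf 11} (2023).

\bibitem{BC11} S. Boucksom, H. Chen, Okounkov bodies of filtered linear series, Compos. Math. {\bf 147} (2011).

\bibitem{CDS15} X. Chen, S. Donaldson, S. Sun, K\"ahler-Einstein metrics on Fano manifolds, I-III, J. Amer. Math. Soc. {\bf 28} (2015).

\bibitem{CE25} C. Cifarelli, C. Esparza, K-polystability of asymptotically conical K\"ahler-Ricci shrinkers, arXiv:2512.03323.

\bibitem{CHTX} Collins, Huang, Tong, Xu, Shrinking K\"ahler-Ricci solitons on toric Fano fibrations, arXiv:2609.24884.

\bibitem{CS19} T. Collins, G. Sz\'ekelyhidi, Sasaki-Einstein metrics and K-stability, Geom. Topol. {\bf 23} (2019).

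\bibitem{CGZ13} D. Coman, V. Guedj, A. Zeriahi, Extension of plurisubharmonic functions with growth control, J. Reine Angew. Math. {\bf 676} (2013).

\bibitem{DP10} J.-P. Demailly, N. Pali, Degenerate complex Monge-Amp\`ere equations over compact K\"ahler manifolds, Internat. J. Math. {\bf 21} (2010).

\bibitem{EZ26} C. Esparza, J. Zhang, A Matsushima theorem, uniqueness and K-polystability for K\"ahler-Ricci shrinkers, arXiv:2610.03592.

\bibitem{EGZ09} P. Eyssidieux, V. Guedj, A. Zeriahi, Singular K\"ahler-Einstein metrics, J. Amer. Math. Soc. {\bf 22} (2009).

\bibitem{FIK03} M. Feldman, T. Ilmanen, D. Knopf, Rotationally symmetric shrinking and expanding gradient K\"ahler-Ricci solitons, J. Differential Geom. {\bf 65} (2003).

\bibitem{HMX14} C. Hacon, J. McKernan, C. Xu, ACC for log canonical thresholds, Ann. of Math. {\bf 180} (2014).

\bibitem{HL23} J. Han, C. Li, On the Yau-Tian-Donaldson conjecture for generalized K\"ahler-Ricci soliton equations, Comm. Pure Appl. Math. {\bf 76} (2023).

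\bibitem{HMQWZ} J. Han, M. Miao, L. Qi, L. Wang, T. Zhang, Stable degenerations of log Fano fibration germs, arXiv:2603.09269.

\bibitem{JM12} M. Jonsson, M. Musta\c{t}\u{a}, Valuations and asymptotic invariants for sequences of ideals, Ann. Inst. Fourier {\bf 62} (2012).

\bibitem{Kis78} C. Kiselman, The partial Legendre transformation for plurisubharmonic functions, Invent. Math. {\bf 49} (1978).

\bibitem{Li18} C. Li, Minimizing normalized volumes of valuations, Math. Z. {\bf 289} (2018).

\bibitem{Li21} C. Li, Notes on weighted K\"ahler-Ricci solitons and application to Ricci-flat K\"ahler cone metrics, arXiv:2107.02088.

\bibitem{Li22} C. Li, $\bG$-uniform stability and K\"ahler-Einstein metrics on Fano varieties, Invent. Math. {\bf 227} (2022).

\bibitem{LTW21} C. Li, G. Tian, F. Wang, On the Yau-Tian-Donaldson conjecture for singular Fano varieties, Comm. Pure Appl. Math. {\bf 74} (2021).

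\bibitem{LTW22} C. Li, G. Tian, F. Wang, The uniform version of Yau-Tian-Donaldson conjecture for singular Fano varieties, Peking Math. J. {\bf 5} (2022).

\bibitem{LX18} C. Li, C. Xu, Stability of valuations: higher rational rank, Peking Math. J. {\bf 1} (2018).

\bibitem{LXZ22} Y. Liu, C. Xu, Z. Zhuang, Finite generation for valuations computing stability thresholds and applications to K-stability, Ann. of Math. {\bf 196} (2022).

\bibitem{Pro26} Properness of the Ding functional implies the existence of a shrinker on a resolution of a K\"ahler cone, preprint, arXiv:2612.15696.

\bibitem{SZ24} S. Sun, J. Zhang, K\"ahler-Ricci shrinkers and Fano fibrations, arXiv:2410.09661.

\bibitem{Tia15} G. Tian, K-stability and K\"ahler-Einstein metrics, Comm. Pure Appl. Math. {\bf 68} (2015).

\bibitem{WZ26} F. Wang, X. Zhu, Singular K\"ahler-Ricci solitons and complete gradient shrinking K\"ahler-Ricci solitons on non-compact manifolds, arXiv:2611.21051.

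\bibitem{Wan12} Y. Wang, On the $C^{2,\alpha}$ regularity of the complex Monge-Amp\`ere equations, Math. Res. Lett. {\bf 19} (2012).

\bibitem{Xu20} C. Xu, A minimizing valuation is quasi-monomial, Ann. of Math. {\bf 191} (2020).

\bibitem{XZ20} C. Xu, Z. Zhuang, On positivity of the CM line bundle on K-moduli spaces, Ann. of Math. {\bf 192} (2020).

\bibitem{XZ25} C. Xu, Z. Zhuang, Stable degenerations of singularities, J. Amer. Math. Soc. {\bf 38} (2025).

\bibitem{Zhu00} X. Zhu, K\"ahler-Ricci soliton typed equations on compact complex manifolds with $C_1(M)>0$, J. Geom. Anal. {\bf 10} (2000).

\end{thebibliography}

\end{document}
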